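\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Transcendental dynamical degrees]{Transcendental dynamical degrees in every characteristic}
\author{Claude}
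\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field. Bell, Diller, Jonsson and Krieger constructed birational self-maps of $\bP^3_K$ with transcendental dynamical degree, provided that $K$ does not have characteristic $2$. We settle the remaining case: over $\F_2$, the map $(x,y,z)\mapsto(y,z,x+y^2+1/y)$ has transcendental dynamical degree. It has an explicit analogue in each positive characteristic. We also attach quadratic birational maps to linear recurrence sequences, and prove that such a map has algebraic dynamical degree if and only if the zero set of the sequence is a finite union of arithmetic progressions. This gives transcendental examples of the least possible degree and dimension over $\F_p(t)$. It also gives a birational map over $\Q$ of dynamical degree $2$ whose reduction modulo every prime has transcendental dynamical degree.
\end{abstract}

\maketitle

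\section{Introduction}
\label{sec:intro}

Throughout, $p$ is a prime, $\N=\{1,2,\dots\}$ and $\N_0=\{0,1,\dots\}$. A single integer counts as an arithmetic progression. The \emph{degree} of a tuple of rational functions on $\bA^d\subset\bP^d$ is the degree of the smallest effective divisor on $\bP^d$ which bounds the poles of all of them; in particular, the zero function has degree $0$. For a rational self-map of $\bA^d$, this is the usual degree of the corresponding self-map of $\bP^d$. If $\Phi$ is a dominant rational self-map with iterates $\Phi^n$, then its (first) \emph{dynamical degree} is
$$\lambda(\Phi):=\lim_{n\to\infty}\deg(\Phi^n)^{1/n}.$$
Since degrees are submultiplicative, the limit exists and is invariant under birational conjugation. It does not change when the ground field is extended.

In the classical examples the sequence $\deg(\Phi^n)$ satisfies a linear recurrence, and so $\lambda(\Phi)$ is algebraic. This led to the following conjecture \cite{BV}, which makes sense over any ground field.

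\begin{conjecture}[Bellon--Viallet]
\label{conj}
The dynamical degree of a birational self-map of $\bP^d$ is an algebraic number.
\end{conjecture}

For $d=2$ this is a theorem of Diller and Favre \cite{DF}, valid over every field (see \cite{BC}). For $d=3$, Hasselblatt and Propp \cite{HP} found birational monomial maps whose degrees satisfy no linear recurrence, although their dynamical degrees are algebraic. The first transcendental dynamical degree, that of a non-invertible self-map of $\bP^2$, is due to Bell, Diller and Jonsson \cite{BDJ}. Bell, Diller, Jonsson and Krieger \cite{BDJK} then disproved Conjecture~\ref{conj} for each $d\ge3$ over every field of characteristic different from $2$; see also \cite{Sug} for the higher dynamical degrees. The maps in \cite{BDJ,BDJK} are compositions of a monomial map with an involution whose construction degenerates in characteristic $2$. In \cite{BDJK} the monomial map comes from a large power of a sufficiently general matrix, and one particular matrix is certified by computer.

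Our main result disproves Conjecture~\ref{conj} in characteristic $2$ as well. The construction works for all $p$, and the source of transcendence is the Frobenius endomorphism.

\begin{theorem}
\label{thm:main}
The birational self-map of $\bP^3$ over $\F_p$ given by
$$\Phi_p(x,y,z)=\left(y,\ z,\ x+y^p+\frac3y+\frac2{z^p}\right)$$
has transcendental dynamical degree.
\end{theorem}

\begin{example}
For $p=2$ this is the cubic map $(x,y,z)\mapsto(y,z,x+y^2+1/y)$. We will see that its dynamical degree is $1/\xi=1.764\ldots$, where $\xi$ is the unique solution in $(0,1/\sqrt2)$ of
$$\sum_{j\ge0}\frac{\xi^{3\cdot2^j}}{1-(2\xi^2)^{2^j}}=\xi .$$
\end{example}

Taking the product of a map with an identity map does not change its dynamical degree. So Theorem~\ref{thm:main}, together with \cite{BDJK} in characteristic $0$ and \cite{DF,BC} for surfaces, decides Conjecture~\ref{conj} in every dimension over every field.

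\begin{corollary}
Let $K$ be any field. There is a birational self-map of $\bP^d$ defined over $K$ with transcendental dynamical degree if and only if $d\ge3$.
\end{corollary}

Our second result concerns a family of quadratic maps, for which we determine exactly when Conjecture~\ref{conj} holds.

\begin{theorem}
\label{thm:quadratic}
Let $K$ be a field, let $A\in\mathrm{GL}_d(K)$, let $\ell$ be a linear form on $K^d$, and let $c\in K^d$ satisfy $\ell(c)=0$. Put
$$Z:=\{n\in\N\colon \ell(A^nc)=0\}.$$
Assume that $Z\ne\N$ and that no positive power of $A$ preserves the hyperplane $\ell=0$. Then
$$\Phi(x):=A\left(x+\frac{c}{\ell(x)}\right)$$
is a birational map of degree $2$, and $\lambda(\Phi)$ is the unique real number $\lambda>1$ with $\sum_{n\in\N\setminus Z}\lambda^{-n}=1$. Moreover, the following are equivalent:
\begin{enumerate}
\item[(i)] $\lambda(\Phi)$ is algebraic;
\item[(ii)] the sequence $\deg(\Phi^n)$ satisfies a linear recurrence;
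\item[(iii)] $Z$ is a finite union of arithmetic progressions.
\end{enumerate}
\end{theorem}

Condition (iii) always holds in characteristic $0$, but it can fail in characteristic $p$. This has the following consequence.

\begin{corollary}
\label{cor:lech}
Write $w=x+y-z$ and consider the map
\begin{equation}
\label{eq:lechmap}
(x,y,z)\longmapsto\left(t\Bigl(x+\frac tw\Bigr),\ (1-t)\Bigl(y+\frac{1-t}w\Bigr),\ z+\frac1w\right).
\end{equation}
\begin{enumerate}
\item[(a)] Over $\F_p(t)$, this is a quadratic birational self-map of $\bP^3$ whose dynamical degree $\mu_p$ is transcendental.
\item[(b)] Let $\Theta$ be the self-map of $\bP^4$ obtained by treating $t$ as a fourth coordinate, which is left fixed. Then $\Theta$ is birational over every field. Its dynamical degree is $2$ over $\Q$, and is the transcendental number $\mu_p$ over $\F_p$, for every prime $p$.
\end{enumerate}
\end{corollary}

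Neither the degree nor the dimension can be lowered in (a). We know of no earlier quadratic example in any characteristic, and of no earlier example of the behaviour in (b). Our method gives no new transcendental dynamical degrees in characteristic $0$; see Remark~\ref{rem:last}.

The paper is organized as follows. Section~\ref{sec:zeros} recalls Derksen's description of the zeros of a linear recurrence sequence, extracts the property of these sets that we need, and outlines the argument. Section~\ref{sec:series} proves two transcendence statements. In Section~\ref{sec:proof} we compute the degrees of the iterates and deduce the results above.

\section{Linear recurrence sequences in positive characteristic}
\label{sec:zeros}

By the Skolem--Mahler--Lech theorem \cite{Lech}, the zeros of a linear recurrence sequence over a field of characteristic $0$ form a finite union of arithmetic progressions. Lech noticed that this fails in characteristic $p$.

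\begin{example}
\label{ex:lech}
For $m\in\N$, the polynomial $t^m+(1-t)^m-1\in\F_p[t]$ is zero if and only if $m=p^j$ for some $j\in\N_0$. Indeed, if $m=p^ju$ with $p\nmid u$, then it is the $p^j$-th power of $t^u+(1-t)^u-1$, in which the coefficient of $t$ is $-u$ when $u>1$. For the same reason, in $\Q[t]$ it is zero only for $m=1$.
\end{example}

The general situation is described by the following theorem of Derksen \cite{Der}, which is closely related to the Mordell--Lang theorem of Moosa and Scanlon \cite{MS}.

\begin{theorem}[Derksen]
\label{thm:derksen}
The zero set of a linear recurrence sequence over a field of characteristic $p$ differs by a finite set from a union of finitely many arithmetic progressions and finitely many sets
\begin{equation}
\label{eq:nested}
\left\{c_0+c_1q^{k_1}+\dots+c_rq^{k_r}\colon k_1,\dots,k_r\in\N_0\right\}\cap\N_0,
\end{equation}
where $q>1$ is a power of $p$ and $c_0,\dots,c_r\in\Q$.
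\end{theorem}

We need only one feature of the sets \eqref{eq:nested}.

\begin{definition}
A set $S\subseteq\N_0$ is \emph{clustered} if for each $\delta>0$ there is $M\in\N$ with the following property: for all large $N$, the set $S\cap[0,N]$ is covered by at most $M$ real intervals of total length at most $\delta N$.
\end{definition}

\begin{corollary}
\label{cor:clustered}
The zero set of a linear recurrence sequence over any field is the disjoint union of a clustered set and a finite union of arithmetic progressions.
\end{corollary}

\begin{proof}
Finite sets are clustered, and so are subsets and finite unions of clustered sets. It is therefore enough to show that the set \eqref{eq:nested} is clustered. Let $D\in\N$ be a common denominator of the $c_i$, and put $B=1+\sum_{i=0}^r|c_i|$ and $G=DB+1$.

Let $N\ge1$ and let $n=c_0+\sum_ic_iq^{k_i}$ lie in $[0,N]$. For some $e\in\{0,\dots,r\}$, the interval $(NG^e,NG^{e+1}]$ contains none of the $q^{k_i}$. Let $\sigma$ be the sum of the terms $c_iq^{k_i}$ with $q^{k_i}>NG^{e+1}$. Then $|D\sigma|\le DBNG^e<NG^{e+1}$. On the other hand, $D\sigma$ is an integer divisible by a power of $q$ larger than $NG^{e+1}$. Hence $\sigma=0$, and after omitting these terms we are left with terms for which $q^{k_i}\le NG^r$.

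Now fix $\epsilon\in(0,1)$ and let $N\ge1/\epsilon$. Omitting also $c_0$ and the terms with $q^{k_i}\le\epsilon N$ changes $n$ by at most $B\epsilon N$. The remaining sum takes at most
$$M(\epsilon):=\bigl(2+\log_q(G^r/\epsilon)\bigr)^r$$
values as $n$ varies. So all such $n$ are covered by at most $M(\epsilon)$ intervals, of total length at most $2B\epsilon M(\epsilon)N$. Since $\epsilon M(\epsilon)\to0$ as $\epsilon\to0$, we are done.
\end{proof}

For Theorem~\ref{thm:main} we use one particular sequence of polynomials, whose degrees matter as well as its zeros. Define $s_m\in\F_p[T]$ for $m\in\N$ by
\begin{equation}
\label{eq:s}
s_1=0,\qquad s_2=2T,\qquad s_3=3,\qquad s_{m+3}=Ts_{m+1}+s_m.
\end{equation}

\begin{proposition}
\label{prop:s}
Let $m=p^ju$ with $p\nmid u$. If $u=1$, then $s_m=0$. If $u=2i$ or $u=2i+3$ with $i\in\N_0$, then $s_m$ is nonzero and has degree $ip^j$.
\end{proposition}

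\begin{proof}
By Newton's identities, $s_m$ is the sum of the $m$-th powers of the roots of $X^3-TX-1$. Hence $s_m=s_u^{p^j}$. Induction on \eqref{eq:s} shows that $s_{2i}=2T^i+\cdots$ for $i\ge1$ and $s_{2i+3}=(2i+3)T^i+\cdots$ for $i\ge0$, where the dots stand for terms of lower degree. The displayed coefficient of $s_u$ is nonzero because $p\nmid u$.
\end{proof}

\subsection{Strategy for the proofs}

Up to conjugation, all our maps are obtained from an automorphism $\Psi$ of the vector group $\bG_a^d$ by adding a term with a pole along a hyperplane $\ell=0$. If an orbit meets this hyperplane, then the pole so created is carried along by $\Psi$. After $n$ steps it produces a pole of $\ell$, whose order $w_n$ is determined by the $n$-th term of a linear recurrence sequence. We compute degrees by equating the numbers of zeros and poles, as in Halburd's method \cite{Hal}. This gives the equation $\sum_{n\ge1}w_n\lambda^{-n}=1$, which has the same shape as the equations for $\lambda$ in \cite{BDJ,BDJK}. There are then two cases.
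\begin{itemize}
\item[(i)] In Theorem~\ref{thm:quadratic}, the map $\Psi$ is linear, and $w_n$ is $0$ or $1$ according as $n\in Z$ or not. We use Corollary~\ref{cor:clustered}.
\item[(ii)] In Theorem~\ref{thm:main}, the entries of $\Psi$ are polynomials in the Frobenius, and $w_n=p^{\deg s_{n+1}}$ whenever $s_{n+1}\neq0$. We use Proposition~\ref{prop:s}.
\end{itemize}
In both cases, if the series $\sum w_nX^n$ is not rational, then the Subspace Theorem prevents it from taking the value $1$ at a positive algebraic number.

\section{Transcendental series}
\label{sec:series}

The method of this section is that of Corvaja and Zannier \cite{CZ}, who applied the Subspace Theorem to lacunary series and to series of the kind first studied by Mahler \cite{Mah}; see also \cite{TZ}. We give complete proofs of the two statements that we need.

\subsection{A consequence of the Subspace Theorem}

Let $L\subset\R$ be a number field, and let $v_0$ be the place given by this embedding. Normalize the absolute values $|\cdot|_v$ of $L$ so that the product formula holds and $|\cdot|_{v_0}$ is the usual absolute value. Put $H(z)=\prod_v\max(1,|z|_v)$ for $z\in L$. If $P$ is a polynomial over $\Z$ of total degree at most $e$, and the absolute values of its coefficients add up to at most $\Lambda\ge1$, then
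\begin{equation}
\label{eq:height}
H\bigl(P(z_1,\dots,z_r)\bigr)\le\Lambda^{[L:\Q]}\bigl(H(z_1)\cdots H(z_r)\bigr)^e.
\end{equation}
Let $\Omega$ be a finite set of places of $L$ containing the archimedean ones. We use the Subspace Theorem in the form \cite[Corollary~7.2.5]{BG}.

\begin{theorem}[Schmidt, Schlickewei]
\label{thm:subspace}
For each $v\in\Omega$, let $L_{0,v},\dots,L_{m,v}$ be linearly independent linear forms on $L^{m+1}$, and let $\epsilon>0$. The nonzero vectors $x=(x_0,\dots,x_m)$ of $\Omega$-integers such that
$$\prod_{v\in\Omega}\prod_{i=0}^m|L_{i,v}(x)|_v<\Bigl(\prod_v\max_i|x_i|_v\Bigr)^{-\epsilon}$$
lie in finitely many proper subspaces of $L^{m+1}$.
\end{theorem}

\begin{proposition}
\label{prop:gap}
Fix $m\in\N$. For each $N$ in an infinite subset of $\N$, let
$$\theta_N=z_{1,N}+\dots+z_{m,N}+\rho_N,$$
where the $z_{i,N}$ and $\rho_N$ are nonzero $\Omega$-integers. Assume that $\theta_N$ and the $z_{i,N}$ have height $e^{O(N)}$, and that $z_{i+1,N}/z_{i,N}$ (for $1\le i<m$) and $\rho_N/z_{m,N}$ tend to $0$ in $\R$. Then there is no $\kappa\in(0,1)$ for which
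\begin{equation}
\label{eq:product}
|\rho_N|\cdot\prod_{v\in\Omega\setminus\{v_0\}}|\theta_N|_v\cdot\prod_{i=1}^m\prod_{v\in\Omega}|z_{i,N}|_v=O(\kappa^N).
\end{equation}
\end{proposition}

\begin{proof}
Take $L_{0,v_0}=x_0-x_1-\dots-x_m$, and $L_{i,v}=x_i$ for all other pairs $(i,v)$. The left side of \eqref{eq:product} is the double product in Theorem~\ref{thm:subspace} at the vector $(\theta_N,z_{1,N},\dots,z_{m,N})$. If \eqref{eq:product} holds, then by the bound on the heights the theorem applies, for some $\epsilon>0$ and all large $N$. So there are $b_0,\dots,b_m\in L$, not all zero, such that $b_0\theta_N+\sum_ib_iz_{i,N}=0$ for infinitely many $N$. This relation reads
$$\sum_{i=1}^m(b_0+b_i)z_{i,N}+b_0\rho_N=0,$$
and its coefficients are not all zero. Dividing by the first term with a nonzero coefficient and letting $N\to\infty$ gives a contradiction.
\end{proof}

\subsection{Two types of series}

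\begin{proposition}
\label{prop:lacunary}
If $S\subseteq\N_0$ is infinite and clustered, and $\xi\in(0,1)$ is algebraic, then $\theta=\sum_{n\in S}\xi^n$ is transcendental.
\end{proposition}

\begin{proof}
Suppose that $\theta$ is algebraic. Let $L=\Q(\xi,\theta)$, and choose $\Omega$ so that $\xi$ and $\theta$ are $\Omega$-units. Put $C=2^{[L:\Q]}H(\xi)$, and choose $\delta\in(0,1/3)$ such that $\kappa:=\xi C^{3\delta}<1$. There is $M\in\N$ such that, for all large $N$, the set $S\cap[0,2N]$ is covered by at most $M$ intervals of total length at most $2\delta N$. Put $\gamma=\delta/M$.

Given a large $N$, cut $S$ into blocks by separating consecutive elements whenever they differ by more than $\gamma N$. Extend each of the covering intervals by $\gamma N$ to the right. The resulting set has measure at most $3\delta N<N$, and it contains the intersection of $[0,2N]$ with the convex hull of any block. So the blocks which meet $[0,N]$ are contained in $[0,2N]$, and their diameters add up to at most $3\delta N$. The number of these blocks lies between $1$ and $1+1/\gamma$. We restrict to an infinite set of $N$ on which this number has a constant value $m$.

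Let $z_{1,N},\dots,z_{m,N}$ be the sums of $\xi^n$ over these blocks, from left to right. Let $\rho_N$ be the sum over the rest of $S$, so that $\theta_N=\theta$. Since $S$ is infinite, $0<\rho_N\le\xi^N/(1-\xi)$. The ratios in Proposition~\ref{prop:gap} are at most $\xi^{\gamma N}/(1-\xi)$, and the heights are $e^{O(N)}$ by \eqref{eq:height}.

If the $i$-th block has diameter $e$, then $z_{i,N}$ is a power of $\xi$ times $P(\xi)$, where $P$ has degree $e$ and coefficients in $\{0,1\}$. The product formula and \eqref{eq:height} give
$$\prod_{v\in\Omega}|z_{i,N}|_v\le H(P(\xi))\le(e+1)^{[L:\Q]}H(\xi)^e\le C^e.$$
Hence the left side of \eqref{eq:product} is $O(\xi^NC^{3\delta N})=O(\kappa^N)$, contradicting Proposition~\ref{prop:gap}.
\end{proof}

\begin{proposition}
\label{prop:mahler}
Let $\xi,\eta\in(0,1)$ be algebraic. Let $Q\in\Z[X,Y]$ have nonnegative coefficients and no constant term, and assume that some monomial $X^aY^b$ occurring in $Q$ satisfies $\xi^a\eta^b<\eta^p$. Then
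$$\theta=\sum_{j\ge0}\frac{Q(\xi^{p^j},\eta^{p^j})}{1-\eta^{p^{j+1}}}$$
is transcendental.
\end{proposition}

\begin{proof}
For real $s>0$ put
$$\psi(s)=(1-\eta^s)\sum_{j\ge0}\frac{Q(\xi^{sp^j},\eta^{sp^j})}{1-\eta^{sp^{j+1}}}.$$
Expanding the geometric series and collecting terms gives an absolutely convergent expansion $\psi(s)=\sum_{i\ge1}c_iu_i^s$. Here the $c_i$ are nonzero integers, and $u_1>u_2>\cdots$ are monomials in $\xi$ and $\eta$ with nonnegative exponents. Only finitely many such monomials exceed a given positive number. So either the expansion is finite or $u_i\to0$.

We first show that the expansion is infinite. The definition of $\psi$ gives
\begin{equation}
\label{eq:functional}
\bigl(1+\eta^s+\dots+\eta^{(p-1)s}\bigr)\psi(s)-\psi(ps)=Q(\xi^s,\eta^s).
\end{equation}
The functions $s\mapsto u^s$, for $u>0$, are linearly independent. We may therefore define a linear form $\nu$ on their span by $\nu(u^s)=\#\{n\in\N\colon u<\eta^{pn}\}$. Each $k\in\N$ is uniquely of the form $pn-i$ with $n\in\N$ and $0\le i<p$, and so
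$$\sum_{i=0}^{p-1}\nu\bigl((\eta^iu)^s\bigr)=\#\{k\in\N\colon u<\eta^k\}=\nu\bigl((u^p)^s\bigr).$$
If the expansion of $\psi$ were finite, then $\nu$ would vanish on the left side of \eqref{eq:functional}. But $\nu$ is positive on the right side, by the hypotheses on $Q$. Hence the expansion is infinite.

Suppose now that $\theta$ is algebraic. Let $L=\Q(\xi,\eta,\theta)$, and choose $\Omega$ so that $\xi$, $\eta$ and $\theta$ are $\Omega$-units. For $N=p^k$ we have
$$\theta_N:=\psi(N)=(1-\eta^N)\theta-\sum_{j=0}^{k-1}Q(\xi^{p^j},\eta^{p^j})\,\frac{1-\eta^N}{1-\eta^{p^{j+1}}}.$$
This is a polynomial over $\Z$ in $\xi,\eta,\theta$. Its degree and the sum of the absolute values of its coefficients are both $O(N)$. So $\theta_N$ is an $\Omega$-integer, and $H(\theta_N)\le C^N$ for some constant $C$, by \eqref{eq:height}.

Choose $m\in\N$ with $\kappa:=Cu_{m+1}<1$, and put $z_{i,N}=c_iu_i^N$ for $1\le i\le m$. The remainder $\rho_N=\theta_N-\sum_iz_{i,N}$ is asymptotic to $c_{m+1}u_{m+1}^N$. Thus the hypotheses of Proposition~\ref{prop:gap} hold as $N$ runs through the large powers of $p$. Each $u_i$ is an $\Omega$-unit, so $\prod_{v\in\Omega}|z_{i,N}|_v$ does not depend on $N$. The left side of \eqref{eq:product} is therefore $O(\kappa^N)$, a contradiction.
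\end{proof}

\section{Proofs of the main results}
\label{sec:proof}

Both theorems rest on the following exact formula.

\begin{theorem}
\label{thm:degrees}
Let $K$ be a field and let $d\ge2$. Let $\Psi$ be an automorphism of the algebraic group $\bG_a^d$ over $K$, let $\ell$ be a nonzero linear form, and let $\iota\colon\bG_a\to\bG_a^d$ be a nonzero homomorphism with $\ell\circ\iota=0$. Put $\ell_n=\ell\circ\Psi^n$ and $a_n=\ell\circ\Psi^n\circ\iota$, and assume that
\begin{equation}
\label{eq:nondeg}
\ell_n\text{ is not identically zero on }V:=\{\ell=0\},\text{ for each }n\in\N.
\end{equation}
Let $\Phi(x)=\Psi\bigl(x+\iota(1/\ell(x))\bigr)$ and $W(X)=\sum_{n\ge1}\deg(a_n)X^n$.
\begin{enumerate}
\item[(A)] The map $\Phi$ is birational, and
\begin{equation}
\label{eq:gf}
\sum_{n\ge0}\deg(\Phi^n)X^n=\sum_{n\ge0}\deg(\Psi^n)X^n+\frac{G_1(X)G_2(X)}{1-W(X)},
\end{equation}
where $G_1=\sum_{n\ge0}\deg(\ell_n)X^n$ and $G_2=\sum_{n\ge1}\deg(\Psi^n\circ\iota)X^n$.
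\item[(B)] If $W(\xi)=1$ for some real $\xi$ with $0<\xi<1/\lambda(\Psi)$, then $\lambda(\Phi)=1/\xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $K$ is algebraically closed. The map $x\mapsto x+\iota(1/\ell(x))$ preserves $\ell$. It is therefore an automorphism of $U:=\bA^d\setminus V$, with inverse $x\mapsto x-\iota(1/\ell(x))$. So $\Phi$ restricts to an open immersion $U\to\bA^d$, and in particular it is birational.

Let $y_n=\ell\circ\Phi^n$, a nonzero rational function on $\bP^d$. Since $\Psi$ is additive, induction on $n$ gives
\begin{align}
\Phi^n&=\Psi^n+\sum_{j=0}^{n-1}(\Psi^{n-j}\circ\iota)(1/y_j),\label{eq:iterate}\\
y_n&=\ell_n+\sum_{j=0}^{n-1}a_{n-j}(1/y_j).\label{eq:y}
\end{align}
Each $\ell_n$ is a nonconstant polynomial. By induction on \eqref{eq:y}, the function $y_n$ has a pole of order exactly $\deg(\ell_n)$ along the hyperplane at infinity $H_\infty$. In particular, $H_\infty$ is not a component of the divisor of zeros $D_n$ of $y_n$.

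\begin{claim}
\label{claim}
If $i\ne j$, then $D_i$ and $D_j$ have no common component.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim}]
Let $V_\infty$ be the hyperplane at infinity of $V\cong\bA^{d-1}$. We first prove the following by induction on $n\in\N$:
\begin{itemize}
\item if $a_n\ne0$, then $y_n$ has a pole along $V$;
\item if $a_n=0$, then $y_n$ is regular at the generic point of $V$, and $y_n|_V$ has a pole along $V_\infty$.
\end{itemize}
For $0<j<n$, the inductive hypothesis shows that $1/y_j$ is regular at the generic point of $V$, and that its restriction to $V$ is either zero or vanishes along $V_\infty$. The same then holds for the term $a_{n-j}(1/y_j)$ of \eqref{eq:y}. The term with $j=0$ is $a_n(1/\ell)$. If $a_n\ne0$, then $a_n$ is nonconstant, so this term has a pole along $V$, and so does $y_n$. If $a_n=0$, then $y_n|_V$ differs from $\ell_n|_V$ by a function with no pole along $V_\infty$. The polynomial $\ell_n|_V$ vanishes at the origin, so it is nonconstant by \eqref{eq:nondeg}, and it has a pole along $V_\infty$. This completes the induction. In particular, $\ord_V(y_n)\le0$ for all $n\in\N$.

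Now let $E$ be a component of some $D_i$, with $i$ minimal, and let $e\in\bA^d$ be its generic point. The functions $1/y_0,\dots,1/y_{i-1}$ are regular at $e$. By \eqref{eq:iterate}, the maps $\Phi^0,\dots,\Phi^i$ are regular at $e$ as maps to $\bA^d$, and $\Phi^j(e)\in U$ for $j<i$. Hence $\Phi^i$ is an open immersion near $e$. It sends $e$ to a point of codimension $1$ at which $\ell$ vanishes, that is, to the generic point of $V$. Since $y_{i+n}=y_n\circ\Phi^i$, we get $\ord_E(y_{i+n})=\ord_V(y_n)\le0$ for all $n\in\N$.
\end{proof}

\textbf{Part (A).} Let $E\ne H_\infty$ be a prime divisor of $\bP^d$. If $E$ occurs in none of $D_0,\dots,D_{n-1}$, then no term of \eqref{eq:iterate} or \eqref{eq:y} has a pole along $E$. Otherwise, by Claim~\ref{claim}, it occurs in exactly one of them, say in $D_j$ with multiplicity $r$. Then only the $j$-th term of each sum can have a pole along $E$. The order of this pole is $r\deg(\Psi^{n-j}\circ\iota)$ in \eqref{eq:iterate}, and $r\deg(a_{n-j})$ in \eqref{eq:y}. Along $H_\infty$ all the $1/y_j$ vanish, so the orders of the poles there are $\deg(\Psi^n)$ and $\deg(\ell_n)$.

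Put $\delta_n=\deg(D_n)$, which is also the degree of the divisor of poles of $y_n$. We have shown that
\begin{align*}
\delta_n&=\deg(\ell_n)+\sum_{j=0}^{n-1}\deg(a_{n-j})\,\delta_j,\\
\deg(\Phi^n)&=\deg(\Psi^n)+\sum_{j=0}^{n-1}\deg(\Psi^{n-j}\circ\iota)\,\delta_j.
\end{align*}
The first identity says that $\sum_n\delta_nX^n=G_1/(1-W)$, and then the second gives \eqref{eq:gf}.

\textbf{Part (B).} The coefficients of $G_1$, $G_2$ and $W$ are nonnegative and $O(\deg\Psi^n)$. So these series converge for $|X|<1/\lambda(\Psi)$, as does $\sum_n\deg(\Psi^n)X^n$. We have $|W(X)|<1$ for $|X|<\xi$, and $G_1(\xi)G_2(\xi)>0$. Hence the right side of \eqref{eq:gf} is holomorphic for $|X|<\xi$ and has a pole at $\xi$. Its radius of convergence, which is $1/\lambda(\Phi)$, therefore equals $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:degrees} over $\F_p$ to
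$$\Psi(x_0,x_1,x_2)=(x_1,x_2,x_0+x_1^p),\qquad\ell=x_0,\qquad\iota(u)=(0,2u^p,3u).$$
Then $\Psi^n=(\ell_n,\ell_{n+1},\ell_{n+2})$ and $\ell_{n+3}=\ell_n+\ell_{n+1}^p$. It follows that $\deg(\ell_n)\le p^{n/2}$, and so $\lambda(\Psi)\le\sqrt p$. Let $F$ be the Frobenius map $u\mapsto u^p$. Comparison with \eqref{eq:s} shows that $a_n=s_{n+1}(F)$ for all $n\in\N_0$.

To check \eqref{eq:nondeg}, embed $\F_p[T]$ in $\F_p[X,X^{-1}]$ by $T=X^2-X^{-1}$, so that $X^{n+3}=X^n+TX^{n+1}$. This is the recurrence for $\ell_n$, with $T$ in place of $F$. So for each $n$ there are $b_0,b_1,b_2\in\F_p[T]$ such that
$$\ell_n=\sum_{i=0}^2b_i(F)(x_i)\qquad\text{and}\qquad X^n=\sum_{i=0}^2b_i(T)X^i.$$
If $\ell_n$ vanishes on the plane $x_0=0$, then $b_1=b_2=0$, and $X^n=b_0(T)$. This is impossible for $n\in\N$, because every nonconstant polynomial in $T$ has a pole at $X=0$.

Next, we have $y_0=x_0$, and \eqref{eq:y} gives
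$$y_1=x_1+\frac2{y_0^p},\qquad y_2=x_2+\frac3{y_0}+\frac2{y_1^p},$$
$$y_3=x_0+x_1^p+\frac2{y_0^{p^2}}+\frac3{y_1}+\frac2{y_2^p}=y_0+y_1^p+\frac3{y_1}+\frac2{y_2^p}.$$
So $h=(y_0,y_1,y_2)$ is a birational map with $h\circ\Phi=\Phi_p\circ h$. Hence $\lambda(\Phi_p)=\lambda(\Phi)$.

A nonzero polynomial of degree $e$ in $F$ is an additive polynomial of degree $p^e$. By Proposition~\ref{prop:s}, the index $n+1=p^ju$ with $p\nmid u$ contributes to $XW(X)$ the term $(pX^2)^{ip^j}$ if $u=2i$, the term $X^{3p^j}(pX^2)^{ip^j}$ if $u=2i+3$, and nothing if $u=1$. Summing over $u$, we obtain
\begin{equation}
\label{eq:W}
XW(X)=\sum_{j\ge0}\frac{Q\bigl(X^{p^j},(pX^2)^{p^j}\bigr)}{1-(pX^2)^{p^{j+1}}},
\end{equation}
where
$$Q(X,Y)=\sum_{\substack{0\le i<p\\ p\nmid2i}}Y^i+X^3\sum_{\substack{0\le i<p\\ p\nmid2i+3}}Y^i.$$
The function $W$ is continuous and increasing on $[0,1/\sqrt p)$, it vanishes at $0$, and the term $j=0$ of \eqref{eq:W} shows that it is unbounded. So there is a unique $\xi\in(0,1/\sqrt p)$ with $W(\xi)=1$, and $\lambda(\Phi_p)=1/\xi$ by Theorem~\ref{thm:degrees}(B).

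Suppose that $\xi$ is algebraic, and put $\eta=p\xi^2\in(0,1)$. The monomial $X^3Y^{p-1}$ occurs in $Q$, and $\xi^3\eta^{p-1}<\eta^p$. By Proposition~\ref{prop:mahler}, the right side of \eqref{eq:W} is transcendental at $X=\xi$. But its value there is $\xi W(\xi)=\xi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Since $Z\ne\N$, both $\ell$ and $c$ are nonzero, and so $d\ge2$. Theorem~\ref{thm:degrees} applies with $\Psi=A$ and $\iota(u)=uc$. Here $W(X)=\sum_{n\in\N\setminus Z}X^n$, and \eqref{eq:gf} becomes
\begin{equation}
\label{eq:gflinear}
\sum_{n\ge0}\deg(\Phi^n)X^n=\frac1{1-X}+\frac{X}{(1-X)^2\,(1-W(X))}.
\end{equation}
In particular $\deg(\Phi)=2$. The sequence $\ell(A^nc)$ satisfies the linear recurrence given by the characteristic polynomial of $A$. As $A$ is invertible, this recurrence can be run backwards, so $\N\setminus Z$ is infinite. Hence there is a unique $\xi\in(0,1)$ with $W(\xi)=1$, and $\lambda(\Phi)=1/\xi$.

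If (iii) holds, then $W$ is rational, and (ii) follows from \eqref{eq:gflinear}. If (ii) holds, then \eqref{eq:gflinear} is an element of $\Q(X)$ with a pole at $\xi$, which gives (i). Finally, assume (i). By Corollary~\ref{cor:clustered}, the set $Z$ is the disjoint union of a clustered set $S$ and a finite union $Z_1$ of arithmetic progressions. The equation $W(\xi)=1$ reads
$$\sum_{n\in S}\xi^n=\frac{\xi}{1-\xi}-\sum_{n\in Z_1}\xi^n-1.$$
The right side lies in $\Q(\xi)$, so it is algebraic. By Proposition~\ref{prop:lacunary} the set $S$ is finite, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lech}]
Let $K_0$ be $\Q$ or $\F_p$. Over $K_0(t)$, the map \eqref{eq:lechmap} is the map $\Phi$ of Theorem~\ref{thm:quadratic} for
$$A=\operatorname{diag}(t,1-t,1),\qquad c=(t,1-t,1),\qquad\ell=x+y-z.$$
No positive power of $A$ preserves the plane $\ell=0$, since $t^n\ne1$. We have $\ell(A^nc)=t^{n+1}+(1-t)^{n+1}-1$, so Example~\ref{ex:lech} determines $Z$. If $K_0=\Q$, then $Z$ is empty and $\lambda(\Phi)=2$. If $K_0=\F_p$, then $Z=\{p^j-1\colon j\in\N\}$. This set is infinite and contains no infinite arithmetic progression, so $\lambda(\Phi)$ is transcendental. This proves (a).

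The map $\Theta$ is birational over $K_0$ because $\Phi$ is birational over $K_0(t)$. For (b), it remains to show that $\lambda(\Theta)=\lambda(\Phi)$. Clearly $\deg(\Theta^n)\ge\deg(\Phi^n)$. For the other direction, let $\delta_n'$ be the degree of $y_n$ as a rational function of $t,x,y,z$. The degree of a sum or a quotient of two rational functions is at most the sum of their degrees. Hence \eqref{eq:y} and \eqref{eq:iterate} give
$$\delta'_n\le(n+1)^2+\sum_{\substack{1\le k\le n\\ k\notin Z}}\delta'_{n-k},\qquad\deg(\Theta^n)\le O(n^2)+3\sum_{j<n}\delta'_j.$$
By the first inequality, the coefficients of $\sum_n\delta'_nX^n$ are bounded by those of $(1-W)^{-1}\sum_n(n+1)^2X^n$, which converges for $|X|<1/\lambda(\Phi)$. The second inequality then yields $\lambda(\Theta)\le\lambda(\Phi)$.
\end{proof}

\begin{remark}
\label{rem:last}
Condition (iii) of Theorem~\ref{thm:quadratic} always holds if $K$ has characteristic $0$, or if $K$ is algebraic over a finite field. So our results do not decide whether a \emph{quadratic} birational self-map of $\bP^3$ over such a field can have transcendental dynamical degree. Also, we prove that $\lambda$ is transcendental by evaluating a series at $1/\lambda$ under the assumption that this point is algebraic. Such an argument says nothing about algebraic relations between different dynamical degrees. In particular, we do not know whether the numbers $\mu_p$ are algebraically independent.
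\end{remark}

\end{document}
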